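\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sgn}{sgn}

\title[Boundedly many random points determine a body]{The distances between boundedly many random points determine a body}
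\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $n$ there is a $k$ such that every convex body in $\R^n$ is determined, up to congruence, by the joint distribution of the mutual distances of $k$ independent uniform random points in it. More generally, this holds for all bounded sets of finite perimeter, and Kendall's shape distribution of $k+2$ points determines such a set up to similarity.
\end{abstract}

\maketitle

\section{Introduction}

Choose $k$ points $X_1,\ldots,X_k$ independently and uniformly from a convex body $E\subset\R^n$, and record only the matrix of distances $(|X_i-X_j|)$. We prove that, once $k$ exceeds a bound depending on $n$ alone, the distribution of this matrix determines $E$ up to congruence. No smoothness or genericity is assumed, and convexity may be replaced by the requirement that $E$ be bounded and of finite perimeter.

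The case $k=2$ is classical. For a convex body, the distribution of $|X_1-X_2|$ carries the same information as the distribution of the length of a random chord, and Blaschke asked whether this determines a planar convex body. Mallows and Clark \cite{MC} showed that it does not. At the other extreme, Gromov's reconstruction theorem \cite[Chapter $3\frac12$]{Gromov} shows that the distributions for \emph{all} $k$ together determine any metric measure space. This leaves the following finite form of Blaschke's question.

\begin{prob}\label{prob}
Is there a number $k$, depending only on $n$, such that the distribution of the distance matrix of $k$ random points determines every convex body in $\R^n$ up to congruence?
\end{prob}

The same question can be asked about Kendall's shape distribution \cite{Kendall}, which remembers the $k$ points only up to similarity. For related inverse problems we refer to M\'emoli and Needham \cite{MN}.

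The difficulty lies in the rotations. If the points are recorded up to translation only, then three of them determine any compactly supported density (see \cite{JK}), and two of them determine a planar convex body up to translation and point reflection, by a theorem of Averkov and Bianchi \cite{AB}. Once rotations are forgotten, no $k$ works for all densities. Indeed, for $k\geqslant 2$ the two densities on the unit disc proportional to $3+\cos\theta\pm\cos k\theta$ are not congruent, but $k$ points do not distinguish them. Positive results are known under genericity assumptions. These include the theorems of Waksman \cite{Waksman} on polygons, of Boutin and Kemper \cite{BK} on finite sets, and of Kakarala \cite{Kakarala} on functions on a compact group with invertible Fourier coefficients.

The closest earlier work without such assumptions is discrete. Pebody \cite{Pebody} solved the corresponding reconstruction problem for multisets in finite abelian groups, and Pebody, Radcliffe and Scott \cite{PRS} proved that a finite subset of the plane is determined by the multiset of its subsets of at most $18$ points, each given up to rigid motion. Their method depends on the commutativity of $SO(2)$. To our knowledge, Problem~\ref{prob} has been open for every $n\geqslant 3$, even for polytopes. We solve it in all dimensions:

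\begin{customthm}{\ref{th:main}}
For every $n\geqslant 2$ there is a number $k=k(n)$ with the following property. Let $G$ be the group of all isometries, or of all orientation-preserving isometries, of $\R^n$. Let $E,E'\subset\R^n$ be bounded sets of positive measure and finite perimeter. If the $G$-orbit of a $k$-tuple of independent uniform random points has the same distribution for $E$ and for $E'$, then $E'=gE$, up to a null set, for some $g\in G$.
\end{customthm}

The version for Kendall's shape distribution is Corollary~\ref{cor:shape}. Our bound $k(n)$ is very large and we do not compute it. It must grow with $n$, since Proposition~\ref{prop:lower} gives $k(n)\geqslant n+1$ already for convex bodies.

The proof passes through number theory. Suppose for simplicity that $E$ has no continuous symmetry. A typical rigid configuration of $\dim G$ points can be placed on the boundary of $E$ in only finitely many ways. Counted with signs, these placements form a finitely supported \emph{integer-valued} function on $G$, and a kinematic formula shows that its correlations can be read off from the distribution of boundedly many random points. We then show that finitely supported integer-valued functions on any subgroup of $GL_D(\C)$ are determined, up to translation, by their correlations of order bounded in terms of $D$ (Proposition~\ref{prop:discrete}). The main tool for this is Breuillard's height gap theorem \cite{Breuillard}.

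\section{Distributions of $k$ random points}

Throughout, $n\geqslant2$ and $G$ is either the group of all isometries of $\R^n$ or the group of orientation-preserving ones. We write $dg$ for a Haar measure on $G$, which is both left and right invariant. Elements of the Lie algebra $\g$ are viewed as vector fields on $\R^n$. A function on $G^l$ or on $(\R^n)^l$ is \emph{invariant} if it is invariant under the diagonal left action of $G$.

A \emph{body} is a bounded Borel subset of $\R^n$ of positive measure and finite perimeter, considered up to null sets. Convex bodies and bounded Lipschitz domains are bodies. We refer to \cite{AFP} for sets of finite perimeter and for the area formula, and to \cite{BH} for CAT(0) spaces.

\begin{defn}
Two bodies $E,E'$ are \emph{$k$-equivalent} if every bounded invariant Borel function on $(\R^n)^k$ has the same average over $E^k$ as over $E'^k$.
\end{defn}

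When $G$ is the full isometry group, this says that the two random distance matrices have the same distribution. Clearly $k$-equivalence implies $j$-equivalence for $j\leqslant k$. Moreover, $2$-equivalent bodies have the same volume, because the probability that $|X_1-X_2|<r$, divided by the volume of a ball of radius $r$, tends to $1/\mathrm{vol}(E)$ as $r\to0$.

We need a discrete counterpart. Let a group $\Gamma$ act freely on a set $X$. For a finitely supported function $a\colon X\to\R$ and any function $F\colon X^j\to\C$, put
$$\langle F,a\rangle=\sum_{x\in X^j}F(x)\,a(x_1)\cdots a(x_j).$$
We write $a\sim_{\Gamma,k}b$ if $\langle F,a\rangle=\langle F,b\rangle$ for all $1\leqslant j\leqslant k$ and all $\Gamma$-invariant $F$ on $X^j$. The translate $\gamma a$ is the function $x\mapsto a(\gamma^{-1}x)$.

For non-empty finite subsets $A,S$ of a group we put
$$A:S=\{g: gS\subseteq A\}.$$
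This set is finite, and it contains $1$ when $S\subseteq A$.

\subsection*{Proofs}

Our first goal is to find, in any finite set $A$ of invertible matrices, a subset $S$ of bounded size for which $A:S$ is degenerate. We use the following consequence of theorems of Jordan, Mal'cev and Platonov.

\begin{fact}[{see \cite[Chapters 3 and 10]{Wehrfritz}}]\label{fact:malcev}
For every $d$ there is a positive integer $J(d)$ such that every virtually solvable subgroup of $GL_d(\C)$ has a triangularisable subgroup of index at most $J(d)$.
\end{fact}

Fix $d\geqslant2$ and put $m=d^3J(d)$. A subset of $GL_d(\C)$ is \emph{in general position} if any $d^2$ or fewer of its elements are linearly independent in the matrix algebra $M_d(\C)$. A \emph{generic set} is a set of $m$ elements in general position.

Let $K\subset\C$ be a number field. For a place $v$ of $K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value, and put $w_v=[K_v:\Q_v]/[K:\Q]$. The weights of the archimedean places sum to $1$, and the product formula reads $\sum_vw_v\log|c|_v=0$ for $c\in K^\times$. If $v$ is archimedean, a \emph{$v$-norm} is a Hermitian norm on $\C^d$, on which $GL_d(K)$ acts through an embedding belonging to $v$. Otherwise a $v$-norm is an ultrametric norm on $K_v^d$. The \emph{standard} $v$-norm is the usual Hermitian norm or the maximum norm, respectively. In the ultrametric case, a basis $(e_i)$ is \emph{orthogonal} for $\beta$ if $\beta(\sum c_ie_i)=\max|c_i|_v\beta(e_i)$.

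\begin{fact}[{\cite[Chapter II.10]{BH}, \cite{Parreau}, \cite[Chapter II]{Weil}}]\label{fact:norms}
Every non-zero vector belongs to an orthogonal basis for a given $v$-norm, and any two $v$-norms $\alpha,\beta$ have a common orthogonal basis $(e_i)$. Put $\lambda_i=\log(\alpha(e_i)/\beta(e_i))$. The formula
$$\dist(\alpha,\beta)=\min_{c\in\R}\Big(\sum_i(\lambda_i-c)^2\Big)^{1/2}$$
makes the set of $v$-norms up to scaling a CAT(0) space. The group $GL_d(K)$ acts on it isometrically by $g\beta=\beta\circ g^{-1}$.
\end{fact}

\begin{fact}[The height gap theorem \cite{Breuillard}]\label{fact:gap}
For every $D$ there is an $\varepsilon_D>0$ with the following property. If $K$ is a number field and a finite set $B\subset GL_D(K)$ generates a group which is not virtually solvable, then
$$\lim_{t\to\infty}\frac1t\sum_vw_v\log^+\max_{g\in B^t}\|g\|_v>\varepsilon_D,$$
where $\|\cdot\|_v$ is the operator norm for the standard $v$-norm.
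\end{fact}

As in \cite{Breuillard}, we measure a matrix at all places at once. An \emph{adelic norm} is a family $\beta=(\beta_v)$ of $v$-norms, all but finitely many of them standard. From now on $\|\cdot\|_v$ is the operator norm for $\beta_v$, and for $g\in GL_d(K)$ we put
$$h_\beta(g)=\sum_vw_v\log\|g\|_v,\qquad \delta_v(g)=\log(\|g\|_v\|g^{-1}\|_v),\qquad \ell_\beta(g)=\sum_vw_v\delta_v(g).$$
The number $\delta_v(g)$ equals $\max\lambda_i-\min\lambda_i$ for the pair $g\beta_v,\beta_v$. Hence
\begin{equation}\label{eq:compare}
0\leqslant\tfrac12\delta_v(g)\leqslant\dist(\beta_v,g\beta_v)\leqslant d\,\delta_v(g).
\end{equation}
We also have $|\det g|_v\leqslant\|g\|_v^d$ and $\|g^{-1}\|_v|\det g|_v\leqslant\|g\|_v^{d-1}$, so the product formula gives
\begin{equation}\label{eq:hl}
0\leqslant h_\beta(g)\leqslant\ell_\beta(g)\leqslant d\,h_\beta(g).
\end{equation}

\begin{lem}\label{lem:jump}
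There are constants $\varepsilon,C>0$, depending only on $d$, such that the following holds. Let $\beta$ be an adelic norm, let $U\subset GL_d(K)$ be a generic set, and put $R=\max_{u\in U}\ell_\beta(u)$.
\begin{enumerate}[(a)]
\item We have $R\geqslant\varepsilon$.
\item If $g,y\in GL_d(K)$ and $h_\beta(guy)\leqslant h_\beta(y)$ for all $u\in U$, then $\ell_\beta(g)\leqslant CR$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) A coset of a triangularisable group spans a proper subspace of $M_d(\C)$, so it contains fewer than $d^2$ elements of $U$. By Fact~\ref{fact:malcev}, $\langle U\rangle$ is not virtually solvable. Let $B\subset GL_{d^2}(K)$ be the image of $U$ under $g\mapsto g\otimes{}^tg^{-1}$. The kernel of this map is central, so $\langle B\rangle$ is not virtually solvable either. The standard operator norm at $v$ of an element of $B^t$ is at most $\exp(t\max_u\delta_v(u))$ times a constant, which is independent of $t$ and equals $1$ for almost all $v$. Fact~\ref{fact:gap} now gives
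$$\varepsilon_{d^2}<\sum_vw_v\max_{u\in U}\delta_v(u)\leqslant mR.$$

(b) Put $q=d^2$. For matrices $Z_1,\ldots,Z_q$, let $\Delta(Z_1,\ldots,Z_q)$ be the determinant of the $q\times q$ array of their entries. Conjugation has determinant $1$ on $M_d$, so $\Delta$ may be computed in any basis. Fix $v$ and an orthogonal basis $(e_i)$ for $\beta_v$. The entries of a matrix $Z$ in this basis satisfy $|z_{ij}|_v\leqslant\|Z\|_v\,\beta_v(e_j)/\beta_v(e_i)$, and the product of these ratios over all $i,j$ is $1$. Therefore
\begin{equation}\label{eq:hadamard}
|\Delta(Z_1,\ldots,Z_q)|_v\leqslant c_v\prod_i\|Z_i\|_v,
\end{equation}
where $c_v=q!$ if $v$ is archimedean and $c_v=1$ otherwise. For a $q$-element subset $I\subseteq U$, taken in some order, we have $\Delta(I)\in K^\times$. Put
$$\theta_v(I)=\log\frac{c_v^2\prod_{u\in I}\|u\|_v}{|\Delta(I)|_v}\geqslant0,\qquad\theta_v=\sum_I\theta_v(I),\qquad\Theta=\sum_vw_v\theta_v.$$
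By the product formula and \eqref{eq:hl}, $\Theta\leqslant\binom mq(2\log q!+qR)$.

Choose non-zero vectors $x,z$ at which $y$ and $g$, respectively, attain their operator norms. Extend $yx$ to an orthogonal basis, and let $Z$ send $yx$ to $z$ and the other basis vectors to $0$. Then $\|gZy\|_v=\|g\|_v\|Z\|_v\|y\|_v$. Write $Z=\sum_{u\in I}t_uu$. Cramer's rule and \eqref{eq:hadamard} give $c_v|t_u|_v\|u\|_v\leqslant e^{\theta_v(I)}\|Z\|_v$, while $\|gZy\|_v\leqslant c_v\max_u|t_u|_v\|guy\|_v$. So some $u\in I$ satisfies
$$\log\|guy\|_v\geqslant\log(\|g\|_v\|u\|_v\|y\|_v)-\theta_v.$$
As $I$ was arbitrary, this inequality fails for at most $q-1$ elements $u\in U$. For those we use $y=u^{-1}g^{-1}(guy)$, which gives
$$\log\|guy\|_v\geqslant\log(\|g\|_v\|u\|_v\|y\|_v)-\delta_v(g)-\delta_v(u).$$
Sum over $u\in U$, and then over $v$ with weights $w_v$. Since $h_\beta(u)\geqslant0$, we obtain
$$mh_\beta(y)\geqslant\sum_{u\in U}h_\beta(guy)\geqslant mh_\beta(g)+mh_\beta(y)-m\Theta-(q-1)\ell_\beta(g)-mR.$$
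By \eqref{eq:hl} and $m\geqslant d^3$ we have $mh_\beta(g)\geqslant q\ell_\beta(g)$. Hence $\ell_\beta(g)\leqslant m(\Theta+R)$, and by (a) this is at most $CR$ for a suitable $C$.
\end{proof}

\begin{lem}\label{lem:centre}
Let $\eta,R>0$ and $L=\lceil(32d/\eta)^2\rceil$. Let $T\subset GL_d(K)$ be a finite set containing $1$, and let $\beta$ be an adelic norm with $\ell_\beta\leqslant R$ on $T$. Then there are a non-empty set $Q\subseteq T$ with $|Q|\leqslant2^L$ and an adelic norm $\beta'$ such that $\ell_{\beta'}\leqslant\eta R$ on $T:Q$.
\end{lem}

\begin{proof}
Put $Q_0=\{1\}$ and $\beta^0=\beta$. If the pair $Q_{i-1},\beta^{i-1}$ is not as required, choose $g_i\in T:Q_{i-1}$ with $\ell_{\beta^{i-1}}(g_i)>\eta R$. Put $Q_i=Q_{i-1}\cup g_iQ_{i-1}\subseteq T$, and let $\beta^i_v$ be the midpoint of $\beta^{i-1}_v$ and $g_i\beta^{i-1}_v$. Suppose, for a contradiction, that this can be done for $i=1,\ldots,L$.

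Fix $v$, and write
$$b_i=\beta_v^i,\qquad s_i=\tfrac12\dist(b_{i-1},g_ib_{i-1}),\qquad \sigma=\Big(\sum_{i=1}^Ls_i^2\Big)^{1/2}.$$
Let $\epsilon_L,\ldots,\epsilon_1\in\{0,1\}$ be independent fair bits, revealed in this order. Put $g=g_L^{\epsilon_L}\cdots g_1^{\epsilon_1}\in Q_L$ and
$$p_j=g_L^{\epsilon_L}\cdots g_{L-j+1}^{\epsilon_{L-j+1}}b_{L-j},\qquad r_j=\dist(p_0,p_j)\qquad(0\leqslant j\leqslant L).$$
Thus $p_0=b_L$ and $p_L=gb_0$. Given the first $j$ bits, $p_j$ is the midpoint of the two possible values of $p_{j+1}$, each at distance $s_{L-j}$ from it. Convexity of the distance and the CAT(0) midpoint inequality give, for the conditional expectation $\EE_j$,
$$\EE_j\,r_{j+1}\geqslant r_j,\qquad\EE_j\,r_{j+1}^2\geqslant r_j^2+s_{L-j}^2.$$

We claim that $\EE\,r_L\geqslant\sigma/4$. We may assume $\sigma>0$. Let $\tau$ be the first $j$ with $r_j\geqslant\sigma/2$, and put $\tau=L$ if there is none. Then $r_\tau\leqslant3\sigma/2$ and $\EE\,r_L\geqslant\EE\,r_\tau$. If $r_\tau\geqslant\sigma/2$ with probability at least $1/2$, the claim follows. Otherwise $\tau=L$ with probability at least $1/2$, so
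$$\EE\,r_\tau^2\geqslant\EE\sum_{j<\tau}s_{L-j}^2\geqslant\sigma^2/2,$$
and hence $\EE\,r_\tau\geqslant\sigma/3$. This proves the claim.

By convexity again, $\dist(b_0,p_0)\leqslant\EE\dist(b_0,p_L)$, so $\EE\,r_L\leqslant2\,\EE\dist(b_0,gb_0)$. Thus
$$\sum_is_i\leqslant\sqrt L\,\sigma\leqslant8\sqrt L\;\EE\dist(\beta_v,g\beta_v).$$
Summing over $v$ with weights $w_v$ and using \eqref{eq:compare}, we get
$$L\eta R<\sum_i\ell_{\beta^{i-1}}(g_i)\leqslant32d\sqrt L\;\EE\,\ell_\beta(g)\leqslant32d\sqrt L\,R.$$
This contradicts the choice of $L$.
\end{proof}

\begin{prop}\label{prop:nogeneric}
Every non-empty finite set $A\subset GL_d(\C)$ has a non-empty subset $S$, of size bounded in terms of $d$, such that $A:S$ contains no generic set.
\end{prop}

\begin{proof}
We first reduce to a number field. Consider the $\Q$-algebra generated by the entries of the elements of $A\cup A^{-1}$ and by the inverses of all non-zero values of $\Delta$ on tuples from $AA^{-1}$. By the Nullstellensatz it has a homomorphism $\phi$ to $\overline{\Q}$. For $S\subseteq A$ we have $A:S\subseteq AA^{-1}$ and $\phi(A:S)\subseteq\phi(A):\phi(S)$, and $\phi$ sends generic subsets of $AA^{-1}$ to generic sets. So it suffices to treat $\phi(A)$, and we assume that $A\subset GL_d(K)$.

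Call a triple $(\beta,y,U)$ \emph{admissible} if $\beta$ is an adelic norm, $y\in A$ maximises $h_\beta$ on $A$, and $U$ is a generic set with $Uy\subseteq A$. Its \emph{size} is $\max_{u\in U}\ell_\beta(u)$. If there is no admissible triple, take $S=\{y\}$, where $y$ maximises $h_\beta$ for some $\beta$. Otherwise the infimum $R_0$ of the sizes is positive by Lemma~\ref{lem:jump}(a), and we choose an admissible triple $(\beta,y,U)$ of size $R<2R_0$.

The set $T=A:(Uy)$ contains $1$, and $\ell_\beta\leqslant CR$ on $T$ by Lemma~\ref{lem:jump}(b). Lemma~\ref{lem:centre}, with $\eta=1/(2C)$, gives a set $Q\subseteq T$ of bounded size and an adelic norm $\beta'$ such that $\ell_{\beta'}\leqslant R/2$ on $T:Q$. Let $y'$ maximise $h_{\beta'}$ on $A$, and put
$$S=QUy\cup\{y'\}\subseteq A.$$
Every $g\in A:S$ lies in $T:Q$ and satisfies $gy'\in A$. So a generic set $U'\subseteq A:S$ would give an admissible triple $(\beta',y',U')$ of size at most $R/2<R_0$, which is impossible.
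\end{proof}

The next argument is a variant of the escape from subvarieties of Eskin, Mozes and Oh \cite{EMO}.

\begin{lem}\label{lem:escape}
Every non-empty finite set $A\subset GL_d(\C)$ has a non-empty subset $S$, of size bounded in terms of $d$, such that $\langle A:S\rangle$ has a reducible subgroup of index bounded in terms of $d$.
\end{lem}

\begin{proof}
Start with $S$ as in Proposition~\ref{prop:nogeneric}, and put $T=A:S$. A maximal subset of $T$ in general position has fewer than $m$ elements, and the spans of its subsets of size less than $d^2$ cover $T$. So $T$ is covered by a family $\mathcal W$ of at most $2^m$ proper subspaces of $M_d(\C)$. At each stage we discard the members of $\mathcal W$ which miss $T$, and we write $\mathcal W_0$ for the set of members of largest dimension.

Suppose that $W_0g\notin\mathcal W_0$ for some $W_0\in\mathcal W_0$ and $g\in T$. Replace $S$ by $S\cup gS\subseteq A$. This replaces $T$ by $T\cap Tg^{-1}$. In $\mathcal W$ we may therefore replace $W_0$ by the subspaces $W_0\cap Wg^{-1}$ with $W\in\mathcal W$, all of which have smaller dimension. This step at most doubles $|S|$ and $|\mathcal W|$, and after at most $|\mathcal W_0|$ such steps the largest dimension drops. Since $T$ always contains $1$, the process stops after a bounded number of steps.

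At that point $\langle T\rangle$ permutes $\mathcal W_0$ by right multiplication. Choose $W_0\in\mathcal W_0$ and $t\in W_0\cap T$. The stabiliser of $W_0$ has index at most $|\mathcal W|$ and lies in the proper subspace $t^{-1}W_0$. By Burnside's theorem it is reducible.
\end{proof}

We now turn to the relation $\sim_{\Gamma,k}$. Reductions to subgroups of the following kind go back to \cite{PRS,RS}.

\begin{lem}\label{lem:reduce}
Let $\Gamma$ act freely on $X$, let $\Gamma'\leqslant\Gamma$, and let $a,b\colon X\to\R$ be finitely supported. Suppose that one of the following holds.
\begin{enumerate}[(a)]
\item $[\Gamma:\Gamma']=r$ and $a\sim_{\Gamma,rk}b$.
\item There is a non-empty set $S\subseteq\supp a$ such that $\Gamma'$ contains every $\gamma\in\Gamma$ with $\gamma S\subseteq\supp a$, and $a\sim_{\Gamma,k+4|S|}b$.
\end{enumerate}
Then $a\sim_{\Gamma',k}\gamma b$ for some $\gamma\in\Gamma$.
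\end{lem}

\begin{proof}
(a) Let $\mathcal P$ be the vector space of functionals $P=\sum_{j=1}^k\langle F_j,\cdot\,\rangle$ with each $F_j$ invariant under $\Gamma'$. Let $\gamma_1=1,\gamma_2,\ldots,\gamma_r$ represent the cosets $\Gamma'\gamma$. For $1\leqslant s\leqslant r$, the power sum $\sum_iP(\gamma_ia)^s$ is a sum of terms $\langle F,a\rangle$ with $F$ a $\Gamma$-invariant function of at most $rk$ variables. So it is the same for $a$ and $b$. Hence the multisets $\{P(\gamma_ia)\}$ and $\{P(\gamma_ib)\}$ agree, and $P(a)=P(\gamma_ib)$ for some $i$. As $\mathcal P$ is not a finite union of proper subspaces, a single $i$ works for all $P$.

(b) Let $\sigma$ be a tuple listing every element of $S$ twice, and let $a[\gamma\sigma]$ be the product of the values of $a$ along $\gamma\sigma$. This is non-negative, and it is positive exactly when $\gamma S\subseteq\supp a$. Taking for $F$ the indicator function of the orbit of $\sigma$, we see that
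$$c:=\sum_{\gamma\in\Gamma}a[\gamma\sigma]=\sum_{\gamma\in\Gamma}b[\gamma\sigma]>0.$$
After translating $b$ we may thus assume that $S\subseteq\supp b$. Suppose that also $\gamma S\subseteq\supp b$. The same reasoning, applied to the tuple $(\sigma,\gamma\sigma)$, gives $\gamma'\in\Gamma$ with $\gamma'S\cup\gamma'\gamma S\subseteq\supp a$. Hence $\gamma\in\Gamma'$. So only elements of $\Gamma'$ contribute to either sum.

Given a $\Gamma'$-invariant function $F$ on $X^j$ with $j\leqslant k$, put $\tilde F(\gamma\sigma,x)=F(\gamma^{-1}x)$, and let $\tilde F$ vanish on the rest of $X^{2|S|+j}$. Then $\tilde F$ is $\Gamma$-invariant, and
$$c\langle F,a\rangle=\langle\tilde F,a\rangle=\langle\tilde F,b\rangle=c\langle F,b\rangle.\qedhere$$
\end{proof}

\begin{prop}\label{prop:discrete}
For every $D$ there is a number $\kappa(D)$ with the following property. Let a subgroup $\Gamma\leqslant GL_D(\C)$ act freely on a set $X$, and let $a,b\colon X\to\Z$ be finitely supported. If $a\sim_{\Gamma,\kappa(D)}b$, then $b=\gamma a$ for some $\gamma\in\Gamma$.
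\end{prop}

\begin{proof}
Since $\sum a^2=\sum b^2$, we may assume that $a\neq0$. Fix $x_0\in\supp a$. We shall apply Lemma~\ref{lem:reduce} a bounded number of times, with $r$ and $|S|$ bounded, where all bounds depend only on $D$. Each time we replace $\Gamma$ by a subgroup and $b$ by a translate. If $\kappa(D)$ is large enough, we still have $a\sim_{\Gamma,9D}b$ at the end.

At each stage let $A=\{\gamma\in\Gamma:\gamma x_0\in\supp a\}$, a finite set containing $1$. For a non-empty subset $S\subseteq A$ of bounded size, Lemma~\ref{lem:reduce}(b), applied to $Sx_0$, lets us replace $\Gamma$ by $\langle A:S\rangle$.

\smallskip
\textbf{Step 1}: we may assume that $\Gamma$ is triangular.

Suppose that the $\Gamma$-module $\C^D$ has a composition factor $\rho\colon\Gamma\to GL_d(\C)$ with $d\geqslant2$. Apply Lemma~\ref{lem:escape} to $\rho(A)$, and lift the resulting subset to a set $S\subseteq A$ of the same size. As $\rho(A:S)\subseteq\rho(A):\rho(S)$, the group $\langle A:S\rangle$ has a subgroup of bounded index on which $\rho$ is reducible. We pass to $\langle A:S\rangle$ and then, by Lemma~\ref{lem:reduce}(a), to this subgroup. The composition length of $\C^D$ increases, so this happens fewer than $D$ times.

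\smallskip
\textbf{Step 2}: we may assume that $\Gamma$ is finite and diagonal.

Whenever $\Gamma$ acts isometrically on a Euclidean space of dimension at most $2D$, we may assume that it fixes a point. Indeed, let $p$ be any point. By Helly's theorem, the smallest closed ball containing $Ap$ is also the smallest closed ball containing $Sp$, for some $S\subseteq A$ with $|S|\leqslant2D+1$. If $\gamma\in A:S$, then the image of this ball under $\gamma^{-1}$ again contains $Sp$. The smallest ball is unique, so $\gamma$ fixes its centre.

Taking $S=\{1\}$, we may assume that $\Gamma$ is finitely generated. The diagonal parts of its elements then form a finitely generated abelian group, which has a homomorphism to $\R$ with finite kernel. Thus $\Gamma$ acts on $\R$ by translations, and by the previous paragraph we may assume that the group of diagonal parts is finite.

Let $V_1\subset\cdots\subset V_D$ be the invariant flag, and suppose that $\Gamma$ is diagonalisable on $V_j$. The lines complementary to $V_j$ in $V_{j+1}$ form an affine space over $\mathrm{Hom}(V_{j+1}/V_j,V_j)$. The group $\Gamma$ acts on it affinely with finite linear part, hence isometrically for some Euclidean structure. So we may assume that $\Gamma$ fixes one of these lines, and it is then diagonalisable on $V_{j+1}$. After $D-1$ such steps, $\Gamma$ is finite and diagonalisable.

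\smallskip
\textbf{Step 3}: the finite diagonal case. Here we follow the Fourier method of Gr\"unbaum and Moore \cite{GM} and Pebody \cite{Pebody}.

Let $x_1,\ldots,x_q$ represent the orbits which meet $\supp a\cup\supp b$, and choose an integer $M>2\max(|a|,|b|)$. Define integer-valued functions on $\Gamma$ by
$$f(\gamma)=\sum_iM^ia(\gamma x_i),\qquad f'(\gamma)=\sum_iM^ib(\gamma x_i).$$
It suffices to show that $f'$ is a translate of $f$. Write the dual group $\widehat\Gamma$ additively. If $\chi_1+\cdots+\chi_j=0$, then $\prod_i\hat f(\chi_i)$ has the form $\langle F,a\rangle$ with $F$ invariant under $\Gamma$. So for $j\leqslant9D$ it equals $\prod_i\hat f'(\chi_i)$. In particular $|\hat f|=|\hat f'|$. Let $\Omega=-\Omega$ be the support of $\hat f$, and put $\omega=\hat f'/\hat f$ on $\Omega$.

Let $\Omega^*$ be the set of sums of at most $3D$ elements of $\Omega$. By the above, the rule $\omega(\sum\chi_i)=\prod\omega(\chi_i)$ gives a well-defined extension of $\omega$ to $\Omega^*$, and this extension is a homomorphism on every subgroup contained in $\Omega^*$.

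Since $f$ takes rational values, Galois conjugation shows that $\Omega$ contains, along with $\chi$, every generator of $\langle\chi\rangle$. By the Chinese remainder theorem, each element of a finite cyclic group is a sum of two or three generators. So $\Omega^*$ contains every sum of at most $D$ groups $\langle\chi\rangle$ with $\chi\in\Omega$. The Sylow $p$-subgroup of $\langle\Omega\rangle$ has rank at most $D$ and is generated by the $p$-parts of the elements of $\Omega$, hence by at most $D$ of them. It therefore lies in $\Omega^*$.

The restrictions of $\omega$ to the Sylow subgroups thus define a character of $\langle\Omega\rangle$. This character agrees with $\omega$ at each $\chi\in\Omega$, because $\omega$ is a homomorphism on $\langle\chi\rangle$. Extending it to $\widehat\Gamma$, we find $\gamma\in\Gamma$ with $\hat f'(\chi)=\chi(\gamma)\hat f(\chi)$ for all $\chi$. So $f'$ is a translate of $f$.
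\end{proof}

It remains to attach integer-valued functions to a body $E$. For $\psi\in C_c^\infty(\R^n)$ put
$$u_\psi(g)=\int_E\psi(g^{-1}z)\,dz.$$
This is a smooth, compactly supported function on $G$. A \emph{polynomial of degree at most $e$} is a real linear combination $P$ of non-empty products of at most $e$ functions $u_\psi$. Given a second body $E'$, we write $P'$ for the same expression formed with $E'$. For $t\in G$ we have $u_\psi(gt)=u_{\psi\circ t^{-1}}(g)$. So right translation, and differentiation along a left-invariant vector field $Y\in\g$, only change the test functions $\psi$, and they do so in the same way for $E$ and $E'$.

A pair $(\mu,\mu')$ of signed measures on $G$ is a \emph{limit pair of degree $e$} if it can be obtained from the pairs $(P\,dg,P'\,dg)$, with $P$ of degree at most $e$, by passing finitely many times to the weak limit of a sequence supported in a fixed compact set.

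\begin{lem}\label{lem:pairs}
Let $E,E'$ be $k$-equivalent bodies, where $k\geqslant2$. Let $(\mu_1,\mu_1'),\ldots,(\mu_l,\mu_l')$ be limit pairs of degree $e$, where $le\leqslant k$. Then every bounded invariant Borel function $F$ on $G^l$ has the same integral against $\mu_1\otimes\cdots\otimes\mu_l$ as against $\mu_1'\otimes\cdots\otimes\mu_l'$.
\end{lem}

\begin{proof}
The integral $\int_Gu_{\psi_1}\cdots u_{\psi_j}\,dg$ is the integral over $E^j$ of the bounded invariant function $z\mapsto\int_G\prod_i\psi_i(g^{-1}z_i)\,dg$. As $E$ and $E'$ have the same volume, it follows that $\int P\,dg=\int P'\,dg$ whenever $P$ has degree at most $k$. If $\mu_i=P_i\,dg$ for all $i$, then the integral of $F$ equals
$$\int_{G^{l-1}}F(1,t_2,\ldots,t_l)\int_GP_1(g)P_2(gt_2)\cdots P_l(gt_l)\,dg\;dt_2\cdots dt_l,$$
so the lemma holds in this case. For continuous $F$ we pass to weak limits in one factor at a time. This shows that the two product measures have the same image under $(g_1,\ldots,g_l)\mapsto(g_1^{-1}g_2,\ldots,g_1^{-1}g_l)$, which gives the lemma for Borel $F$.
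\end{proof}

\begin{fact}[{De Giorgi, see \cite[Section 3.5]{AFP}}]\label{fact:degiorgi}
The reduced boundary $\Sigma$ of a body $E$ is a bounded Borel set of finite $(n-1)$-dimensional Hausdorff measure $\mathcal H$. It carries a Borel field $\nu$ of unit vectors such that $\int_E\operatorname{div}V=\int_\Sigma\langle V,\nu\rangle\,d\mathcal H$ for every smooth vector field $V$. Some subset $\Sigma_0\subseteq\Sigma$ of full measure is a countable disjoint union of Borel pieces of $C^1$ hypersurfaces with normal $\nu$. The pair $(\Sigma,\nu)$ is preserved by every isometry which preserves $E$ up to a null set.
\end{fact}

The elements of $G$ which preserve $E$ up to a null set form a compact group. Let $H$ be its identity component, $\h$ the Lie algebra of $H$, and $N$ the normaliser of $H$ in $G$. By Fact~\ref{fact:degiorgi}, a field $Z\in\g$ lies in $\h$ if and only if $\langle Z,\nu\rangle=0$ almost everywhere on $\Sigma$. We write $\lambda_{Hg}$ for the $H$-invariant probability measure on the coset $Hg$.

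Fix a radial mollifier supported in the unit ball, and let $\psi_{y,r}$ be its copy with centre $y$, radius $r$ and integral $1$. The following lemma is a signed kinematic formula, in the spirit of Poincar\'e's formula (see \cite{Santalo}).

\begin{lem}\label{lem:kinematic}
Let $e=\dim G-\dim H$ and let $Y_1,\ldots,Y_e\in\g$. For $x\in(\R^n)^e$ and $0<r\leqslant1$ put
$$P_{x,r}=\det\big(Y_ju_{\psi_{x_i,r}}\big)_{i,j=1}^e.$$
There are a continuous function $c$ on $G$, a $G$-invariant set $\mathcal X\subseteq(\R^n)^e$ of full measure, and signed measures $\tau_x$ on $G$ for $x\in\mathcal X$, with the following properties.
\begin{enumerate}[(a)]
\item The function $c$ is constant on each coset $Hg$, and $|c|$ is constant on each coset $Ng$. If the $Y_j$ span a complement of $\h$, then $c(1)\neq0$.
\item Each $\tau_x$ is a finite sum of measures $\pm\lambda_{Hg}$ over distinct cosets, and $\tau_x\neq0$ for $x$ in a set of positive measure. For $t\in G$, the measure $\tau_{tx}$ is the image of $\tau_x$ under $g\mapsto gt^{-1}$.
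\item For $x\in\mathcal X$, the measures $P_{x,r}\,dg$ are supported in a fixed compact set and converge weakly to $c\,\tau_x$ as $r\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
By Fubini's theorem we may remove an $H$-invariant null set from $\Sigma$ and $\Sigma_0$ so that, for every $z\in\Sigma$, we have $hz\in\Sigma_0$ for almost all $h\in H$, and $\langle Z(z),\nu(z)\rangle=0$ for all $Z\in\h$. Let $Z_1,\ldots,Z_e$ be a basis of a complement of $\h$, and for $z\in\Sigma^e$ put
$$W(z)=\det\big(\langle Z_j(z_i),\nu(z_i)\rangle\big)_{i,j=1}^e.$$
This function is bounded. It is not zero almost everywhere, since the functions $\langle Z_j,\nu\rangle$ are linearly independent in $L^2(\Sigma)$.

For $t\in N$, the map $\Ad t$ has determinant $\pm1$ on $\g$, as $G$ is unimodular, and on $\h$, as $H$ is compact. So its determinant on $\g/\h$ is $\pm1$, and it is $1$ if $t\in H$. Hence $W$ is $H$-invariant. Let $c_0(g)$ be the determinant of the vectors $-\Ad(g)Y_j$ in the basis $(Z_j)$ of $\g/\h$. The same remark shows that $c_0$ satisfies (a).

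The fields in $\g$ are divergence free, so Fact~\ref{fact:degiorgi} gives
$$(Yu_\psi)(g)=-\int_\Sigma\psi(g^{-1}z)\,\big\langle(\Ad(g)Y)(z),\nu(z)\big\rangle\,d\mathcal H(z).$$
Writing $dz$ for the product measure on $\Sigma^e$, we obtain
\begin{equation}\label{eq:P}
P_{x,r}(g)=c_0(g)\int_{\Sigma^e}W(z)\prod_i\psi_{x_i,r}(g^{-1}z_i)\,dz.
\end{equation}

We claim that there is a constant $\alpha>0$ such that, for every Borel function $\Phi\geqslant0$ on $G\times(\R^n)^e$,
\begin{equation}\label{eq:area}
\int_G\int_{\Sigma^e}\Phi(g,g^{-1}z)\,|W(z)|\,dz\,dg=\alpha\int_{(\R^n)^e}\ \sum_{Hg\,:\,gx\in\Sigma^e}\ \int\Phi(\cdot,x)\,d\lambda_{Hg}\;dx.
\end{equation}
It suffices to work over an open set on which the bundle $G\to H\backslash G$ is trivial. There we have a smooth map $\vartheta$ to $H$ with $\vartheta(hg)=h\vartheta(g)$. Give $G$ a right-invariant metric in which the $Z_j$ are orthonormal and orthogonal to $\h$, and consider the map
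$$(g,z)\mapsto(g^{-1}z,\vartheta(g))\in(\R^n)^e\times H,\qquad z\in\Sigma_0^e.$$
Its source and target both have dimension $ne+\dim H$. Its derivative sends $(Z,v_1,\ldots,v_e)$, where $Z\in\g$ and $v_i\perp\nu(z_i)$, to the vectors $v_i-Z(z_i)$, moved by $g^{-1}$, together with $d\vartheta(Z)$. Split the source into the $v_i$, the subspace $\h$ and the span of the $Z_j$. Split the target into the components orthogonal to the $\nu(z_i)$, the tangent space of $H$ and the components along the $\nu(z_i)$. The derivative is then block triangular. The first two diagonal blocks are isometries, and the third has determinant $\pm W(z)$. So \eqref{eq:area} is the area formula for this map, with $\alpha$ accounting for the normalisation of the Haar measures.

Put $c=\alpha c_0$ and
$$\tau_x=\sum_{Hg\,:\,gx\in\Sigma^e}\sgn W(gx)\,\lambda_{Hg}.$$
If $x$ ranges over a bounded set, then the elements $g$ with $gx\in\Sigma^e$ stay in a compact set. So \eqref{eq:area} shows that the number of terms in $\tau_x$ is a locally integrable function of $x$. It also shows that $\tau_x\ne0$ on a set of positive measure. By \eqref{eq:P} and \eqref{eq:area},
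$$P_{x,r}\,dg=c\,\tau_{x,r},\qquad\text{where}\quad\tau_{x,r}=\int\tau_{y}\prod_i\psi_{x_i,r}(y_i)\,dy.$$
Let $\mathcal X$ be the set of $x$ for which $\tau_x$ is a finite sum and $\tau_{x,r}\to\tau_x$ weakly. Apply Lebesgue's differentiation theorem to the number of terms in $\tau_x$, and to $x\mapsto\int\varphi\,d\tau_x$ for $\varphi$ in a countable dense subset of $C_0(G)$. It shows that $\mathcal X$ has full measure. Finally, $\tau_{tx}$ is the image of $\tau_x$ under $g\mapsto gt^{-1}$. The same holds for $\tau_{tx,r}$ and $\tau_{x,r}$, because the mollifier is radial. So $\mathcal X$ is $G$-invariant.
\end{proof}

\begin{lem}\label{lem:linear}
The group $N/H$ embeds in $GL_D(\C)$ for some $D=D(n)$ depending only on $n$.
\end{lem}

\begin{proof}
Place the origin at a fixed point of $H$. Let $V$ be the fixed subspace of $H$, and let $N_0$ and $C_0$ be the normaliser and the centraliser of $H$ in $O(n)$. Restriction to $V$ and passage to the linear part embed $N/H$ in $\mathrm{Isom}(V)\times N_0/H$. So it suffices to treat the compact Lie group $N_0/H$.

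Let $T$ be a maximal torus of $H$. Every coset of $H$ in $N_0$ contains an element normalising $T$, and such an element permutes the at most $n$ weights of $T$ on $\C^n$. If it fixes them all, then it centralises $T$ and therefore induces an inner automorphism of $H$. Hence $[N_0:HC_0]\leqslant n!$. The group $C_0$ is a product of at most $n$ orthogonal, unitary and symplectic groups, so $N_0/H$ has at most $2^nn!$ components. There are only finitely many isomorphism types of compact connected Lie groups of each dimension. So the identity component of $N_0/H$ has a faithful representation of bounded degree, and we induce it to $N_0/H$.
\end{proof}

\begin{thm}\label{th:main}
For every $n\geqslant2$ there is a number $k=k(n)$ such that any two $k$-equivalent bodies $E,E'\subset\R^n$ satisfy $E'=gE$, up to a null set, for some $g\in G$.
\end{thm}

\begin{proof}
Let $\kappa=\max(\kappa(D(n)),4)$, with the notation of Proposition~\ref{prop:discrete} and Lemma~\ref{lem:linear}, and put
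$$k=(\kappa+2)(\dim G+1).$$
Let $H,H'$ be the identity components of the symmetry groups of $E,E'$. We may assume that $\dim H\leqslant\dim H'$. Let $N$ be the normaliser of $H$, and let $Y_1,\ldots,Y_e$ be a basis of a complement of $\h$.

If $\dim H'=\dim H$, then Lemma~\ref{lem:kinematic} applies to both bodies with these $Y_j$. If $\dim H'>\dim H$, then $P'_{x,r}=0$ for all $x$ and $r$, because the functions $u'_\psi$ are invariant under left translation by $H'$. In either case there is an invariant set of full measure of points $x\in\mathcal X$ at which both $P_{x,r}\,dg$ and $P'_{x,r}\,dg$ converge as described. Choose $x$ in this set with $\tau_x\neq0$. After moving $x$ by an element of $G$, we may assume that the coset $H$ itself occurs in $\tau_x$. We obtain a limit pair of degree $e$,
$$\mu=\sum a_0(Hg)\,\lambda_{Hg},\qquad\mu'=\sum b_0(H'g)\,\lambda_{H'g},$$
in which both sums are finite and $a_0(H)\neq0$.

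Let $F_0$ be the indicator function of the invariant set $\{(g_1,g_2):g_1^{-1}g_2\in H\}$. Suppose that $H_1\leqslant G$ is compact and connected, with $\dim H_1=\dim H$. The integral of $F_0$ against $\lambda_{H_1g_1}\otimes\lambda_{H_1g_2}$ is the Haar measure in $H_1$ of $H_1\cap g_1Hg_2^{-1}$, and this set is empty or a coset of $H_1\cap g_1Hg_1^{-1}$. Thus
\begin{equation}\label{eq:cosets}
\int F_0\,d(\lambda_{H_1g_1}\otimes\lambda_{H_1g_2})=
\begin{cases}1&\text{if }g_1^{-1}H_1g_1=H\text{ and }H_1g_1=H_1g_2,\\0&\text{otherwise.}\end{cases}
\end{equation}
Put $\Gamma=N/H$. By Lemma~\ref{lem:pairs} and \eqref{eq:cosets},
$$\int F_0\,d(\mu'\otimes\mu')=\int F_0\,d(\mu\otimes\mu)=\sum_{\gamma\in\Gamma}a_0(\gamma)^2>0.$$
So $\mu'\neq0$, which forces $\dim H'=\dim H$. Then \eqref{eq:cosets} shows that $H'$ is conjugate to $H$. Moving $E'$ by an element of $G$, which translates $\mu'$ on the left, we may assume that $H'=H$. From now on we restrict $a_0$ and $b_0$ to $\Gamma$. Then $\sum a_0^2=\sum b_0^2$. By Lemma~\ref{lem:kinematic}(a) and (b), each of $|a_0|$ and $|b_0|$ takes exactly one non-zero value.

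Fix a representative for each of the finitely many cosets occurring in $\mu$ or $\mu'$, using $1$ for $H$, and write $g_\gamma$ for the representative of $\gamma$. For $y\in\R^n$, the pair $(u_{\psi_{y,r}}\mu,\,u'_{\psi_{y,r}}\mu')$ is a limit pair of degree $e+1$. The function $u_{\psi_{y,r}}$ is constant on each coset $Hg$, and for fixed $g$ we have $u_{\psi_{y,r}}(g)\to1_E(gy)$ as $r\to0$ for almost every $y$. The same holds for $E'$. So, for all $y$ in a set $\mathcal Y$ of full measure, we get a limit pair of degree $e+1$ consisting of finite combinations of the measures $\lambda_{Hg}$, with coefficients on $\Gamma$ equal to
$$a_0(\gamma)1_E(g_\gamma y)\qquad\text{and}\qquad b_0(\gamma)1_{E'}(g_\gamma y).$$

Suppose, for a contradiction, that the conclusion of the theorem fails. Then we can choose $y_1,\ldots,y_q\in\mathcal Y$ such that
\begin{equation}\label{eq:witness}
\text{for each }\gamma\in\supp b_0\text{ there is an }i\text{ with }1_{E'}(g_\gamma y_i)\neq1_E(y_i).
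\end{equation}
Let $(\mu_i,\mu_i')$ be the limit pair attached to $y_i$, with coefficients $a_i,b_i$ on $\Gamma$, and put $(\mu_0,\mu_0')=(\mu,\mu')$. The group $\Gamma$ acts freely on $X=\Gamma\times\{0,\ldots,q\}$. Define $a(\gamma,i)=a_i(\gamma)$ and $b(\gamma,i)=b_i(\gamma)$.

We claim that $a\sim_{\Gamma,\kappa}b$. It is enough to test this on the indicator function of the orbit of a tuple $((\gamma_1,i_1),\ldots,(\gamma_l,i_l))$ with $l\leqslant\kappa$. Let $\mathcal O\subseteq N^l$ be the preimage of the $\Gamma$-orbit of $(\gamma_1,\ldots,\gamma_l)$, and consider the invariant Borel function
$$F(g,g',g_1,\ldots,g_l)=F_0(g,g')\,1_{\mathcal O}(g^{-1}g_1,\ldots,g^{-1}g_l).$$
By \eqref{eq:cosets}, only $g\in N$ contributes to the integral of $F$ against $\mu\otimes\mu\otimes\mu_{i_1}\otimes\cdots\otimes\mu_{i_l}$. As $\mathcal O$ is $N$-invariant, this integral equals
$$\Big(\sum_{\gamma\in\Gamma}a_0(\gamma)^2\Big)\sum_{\gamma\in\Gamma}a_{i_1}(\gamma\gamma_1)\cdots a_{i_l}(\gamma\gamma_l).$$
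By Lemma~\ref{lem:pairs} it equals the same expression in $b$. The first factors are equal and non-zero, so the claim follows.

In particular $\sum a_0^4=\sum b_0^4$. Together with $\sum a_0^2=\sum b_0^2$, this shows that $|a_0|$ and $|b_0|$ have the same non-zero value. Dividing by it, we may assume that $a$ and $b$ take values in $\{0,\pm1\}$. By Proposition~\ref{prop:discrete} and Lemma~\ref{lem:linear}, $b=\gamma a$ for some $\gamma\in\Gamma$. Thus $b_i(\gamma)=a_i(H)$ for all $i$. For $i=0$ this gives $\gamma\in\supp b_0$. For $i\geqslant1$ it then gives $1_{E'}(g_\gamma y_i)=1_E(y_i)$, contradicting \eqref{eq:witness}.
\end{proof}

Let $\tilde G$ be the group of similarities generated by $G$ and the positive dilations. The distribution of the $\tilde G$-orbit of a tuple of independent uniform points is its \emph{shape distribution}. To recover the scale from it, we use an argument of Kotlarski \cite{Kotlarski}.

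\begin{cor}\label{cor:shape}
If $k(n)+2$ random points have the same shape distribution for two bodies $E,E'\subset\R^n$, then $E'=gE$, up to a null set, for some $g\in\tilde G$.
\end{cor}

\begin{proof}
Write $k=k(n)$ and $\varphi(t)=\EE\,|X_1-X_2|^{it}$, and let $\varphi'$ be the corresponding function for $E'$. Both are holomorphic for $|\operatorname{Im}t|<1$. Ratios of distances are $\tilde G$-invariant, so the shape distribution of three pairs of points determines $\varphi(s)\varphi(t)\varphi(-s-t)$ for real $s,t$. Near $0$, the function $f=\log(\varphi'/\varphi)$ therefore satisfies $f(s)+f(t)+f(-s-t)=0$. Hence $f(t)=ict$ with $c\in\R$, and after dilating $E'$ we have $\varphi=\varphi'$.

For a bounded $\tilde G$-invariant Borel function $F$ of $k$ points, the shape distribution of $k+2$ points determines
$$\EE\big[F(X_1,\ldots,X_k)\,|X_1-X_2|^{it}\big]\,\varphi(-t).$$
The zeros of $\varphi$ are isolated. So the joint distribution of $|X_1-X_2|$ and the $\tilde G$-orbit of $(X_1,\ldots,X_k)$ is the same for both bodies. These two data determine the $G$-orbit, and Theorem~\ref{th:main} applies.
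\end{proof}

Lastly, a simple example shows that the number of points must grow with the dimension.

\begin{prop}\label{prop:lower}
For every $n\geqslant2$ there are two non-congruent convex bodies in $\R^n$ for which the distance matrix of $n$ random points has the same distribution.
\end{prop}

\begin{proof}
Take a solid ellipsoid centred at the origin, whose axes are the coordinate axes and have distinct lengths. Its symmetries are the sign changes $s\in\{\pm1\}^n$. Put $\chi(s)=s_1\cdots s_n$. For each $i$, cut off a small cap at the positive end of the $i$th axis by a hyperplane perpendicular to that axis. Let $B$ be a further small cap inside the open positive orthant. Form $E^+$ by also cutting off the caps $sB$ with $\chi(s)=1$, and form $E^-$ by cutting off those with $\chi(s)=-1$. We take all the caps to be disjoint.

An isometry from $E^+$ to $E^-$ preserves the ellipsoid, so it is a sign change. The caps on the axes force it to be the identity. Thus the two bodies are not congruent.

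On the other hand, $1_{E^\pm}=f_0+f_1+\cdots+f_n\pm f_\chi$, where $f_0$ is invariant under sign changes, $f_i$ transforms by the character $s_i$, and $f_\chi$ transforms by $\chi$. Expand the $n$th tensor power and average it over the sign changes. A term with an odd number of factors $f_\chi$ survives only if it also contains each of $f_1,\ldots,f_n$, which requires at least $n+1$ factors. So the average is the same for $E^+$ and $E^-$, and hence so is the distribution of the distance matrix.
\end{proof}

\end{document}
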